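\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
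\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\begin{document}

\title[Entropy solutions in nonlinear elastodynamics]{Global Existence and Sharp Non-uniqueness of Entropy Solutions in Nonlinear Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the motion of a hyperelastic body in dimension $d\geq2$ whose stored energy is rank-one convex and blows up under total compression. First, we prove that admissible $C^1$ data of any size have a global entropy solution. It conserves energy locally, it is a homeomorphism at every time, and its deformation gradient lies in $L^p$ for all $p<\infty$. Unless the body starts at rest in equilibrium, there are infinitely many such solutions. The range of $p$ is sharp: for a standard class of polyconvex energies, an entropy solution with bounded deformation gradient agrees with the classical solution as long as the latter exists. Second, for the same class and all smooth data, we construct infinitely many global weak solutions with bounded deformation gradient. These satisfy the balance of momentum in both material and spatial form, but no energy inequality is imposed on them.
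\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded domain with smooth boundary. The subject of this paper is the system of nonlinear elastodynamics for a clamped body with reference configuration $\Omega$:
\begin{equation}\label{eq:ed}
\begin{aligned}
\partial_t^2y&=\div DW(\nabla y)&&\text{in }(0,\infty)\times\Omega,\\
y&=y_0&&\text{on }(0,\infty)\times\partial\Omega,\\
(y,\partial_ty)&=(y_0,v_0)&&\text{at }t=0.
\end{aligned}
\end{equation}
Here $y(t,x)\in\R^d$ is the position of the particle $x$. We write $v=\partial_ty$, $F=\nabla y$ and $J=\det F$. The stored energy is defined on $\M_+=\{F\in\R^{d\times d}:\det F>0\}$, and our basic assumption is
\begin{equation}\tag{W}\label{W}
W\in C^1(\M_+;[0,\infty))\text{ is rank-one convex},\qquad W(F)\to\infty\ \text{ as }\det F\to0.
\end{equation}
Rank-one convexity is the hyperbolicity condition for \eqref{eq:ed}. The blow-up says that compressing matter to zero volume costs infinite energy.

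We call the data \emph{admissible} if $y_0,v_0\in C^1(\Ob;\R^d)$, $y_0$ is injective with $\det\nabla y_0>0$ on $\Ob$, and $v_0=0$ on $\partial\Omega$. We call them \emph{stationary} if moreover $v_0=0$ and $\div DW(\nabla y_0)=0$ in distributions. Put
\[
\eta(v,F)=\tfrac12|v|^2+W(F),\qquad \eta_0=\eta(v_0,\nabla y_0),\qquad E_0=\int_\Omega\eta_0\,dx.
\]
Smooth solutions satisfy $\partial_t\eta=\div(DW(F)^Tv)$, which leads to the usual notion of solution.

\begin{definition}\label{def:sol}
A map $y$ is a (global) weak solution of \eqref{eq:ed} if $y=y_0$ at $t=0$ and on $\partial\Omega$, $J>0$ a.e., for every $T>0$
\[
y\in L^\infty(0,T;W^{1,1}),\quad \eta(v,F)\in L^\infty(0,T;L^1),\quad \Sigma:=DW(F)\in L^1((0,T)\times\Omega),
\]
and for all $\phi\in C_c^\infty([0,\infty)\times\Omega;\R^d)$
\begin{equation}\label{eq:mom}
\iint\big(v\cdot\partial_t\phi-\Sigma:\nabla\phi\big)\,dx\,dt+\int v_0\cdot\phi(0)\,dx=0.
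\end{equation}
It is an entropy solution if, with $e:=\eta(v,F)$ and $q:=DW(F)^Tv$, we also have $q\in L^1((0,T)\times\Omega)$ for every $T$, and
\begin{equation}\label{eq:en}
\iint\big(e\,\partial_t\psi-q\cdot\nabla\psi\big)\,dx\,dt+\int\eta_0\,\psi(0)\,dx\geq0
\end{equation}
for all $0\leq\psi\in C_c^\infty([0,\infty)\times\Ob)$. It is conservative if \eqref{eq:en} is an equality.
\end{definition}

Since the work of Ball \cite{Bal77}, energy minimizers are known to exist for coercive polyconvex energies which blow up as in \eqref{W}. There is no comparable theory in dynamics. Global existence and uniqueness is Problem 12 in Ball's list \cite{Bal02}. To our knowledge, the existence of global weak solutions for general large data in dimension $d\geq2$ has been open for such energies, even without the entropy condition.

For some statements we use the following class of polyconvex energies:
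\begin{equation}\tag{S}\label{S}
W(F)=\kappa|F|^2+G(m(F))+h(\det F),\qquad W(QF)=W(F)\ \text{ for }Q\in SO(d).
\end{equation}
Here $\kappa>0$, $m(F)$ is the list of all minors of $F$, and $G\geq0$ is smooth and convex. The function $h\geq0$ is smooth on $(0,\infty)$, with $h''>0$, $h(0+)=\infty$ and $s|h'(s)|\leq C(1+h(s))$ for $s\leq1$. Condition \eqref{S} implies \eqref{W}. Up to additive constants, it covers the compressible neo-Hookean and Mooney--Rivlin energies
\[
c_1|F|^2+c_2|\cof F|^2+c_3J^2-c_4\log J,\qquad c_2\geq0,\quad c_1,c_3,c_4>0.
\]

Our first main result gives global existence and identifies the integrability of $\nabla y$ at which weak-strong uniqueness is lost.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $(y_0,v_0)$ be admissible.

\noindent(1) Assume \eqref{S}, and let $\bar y\in C^\infty([0,T]\times\Ob)$ solve \eqref{eq:ed} on $[0,T]$ with $\det\nabla\bar y>0$. Then every entropy solution with $\nabla y\in L^\infty((0,T)\times\Omega)$ equals $\bar y$ on $[0,T]$.

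\noindent(2) Assume \eqref{W}. Then \eqref{eq:ed} has a global conservative entropy solution such that
\begin{equation}\label{eq:reg}
\begin{gathered}
y\in C([0,\infty);W^{1,p})\ \text{ for all }p<\infty,\qquad v\in C([0,\infty);L^2),\\
DW(F),\ DW(F)^Tv\in L^\infty_{\rm loc}([0,\infty);L^1),
\end{gathered}
\end{equation}
and $y(t):\Ob\to y_0(\Ob)$ is a homeomorphism for every $t$. If the data are not stationary, then for each $T>0$ infinitely many such solutions are distinct on $[0,T]$.
\end{theorem}

Part (2) requires no smallness and no growth condition. Part (1) requires no lower bound on the Jacobian of the weak solution. The closest earlier existence result is that of Demoulini, Stuart and Tzavaras \cite{DST01}. Their solutions are measure-valued, and their growth conditions exclude the blow-up in \eqref{W}. The closest non-uniqueness result for entropy solutions is that of Pericak-Spector and Spector \cite{PSS88}. It concerns special data and slowly growing energies, and the second solution opens a cavity. Our solutions are continuous and injective.

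We deduce part (2) from an approximation theorem.

\begin{theorem}\label{thm:h}
Assume \eqref{W} and let the data be admissible. Let $\bar y\in C^2([0,\infty);C^1(\Ob))$ satisfy the initial and boundary conditions in \eqref{eq:ed}, $\det\nabla\bar y>0$ on $[0,\infty)\times\Ob$, and
\[
\bar E(t):=\int_\Omega\eta(\partial_t\bar y,\nabla\bar y)\,dx<E_0\qquad\text{for all }t>0.
\]
For every $\eps>0$ and $p<\infty$ there is a conservative entropy solution $y$ which satisfies \eqref{eq:reg}, is a homeomorphism onto $y_0(\Ob)$ at every time, and obeys
\[
\sup_{t\geq0}\big(\|y(t)-\bar y(t)\|_{C^0}+\|\nabla y(t)-\nabla\bar y(t)\|_{L^p}\big)\leq\eps.
\]
\end{theorem}

When $F$ is unbounded and the stress is only integrable, \eqref{eq:mom} need not imply the balance of momentum in spatial coordinates. With the Kirchhoff stress $\tau(F)=DW(F)F^T$, that balance reads
\begin{equation}\label{eq:spatial}
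\iint\Big(v\cdot(\partial_t\phi)(t,y)+\big(v\otimes v-\tau(F)\big):(\nabla\phi)(t,y)\Big)dx\,dt+\int v_0\cdot\phi(0,y_0)\,dx=0
\end{equation}
for $\phi\in C_c^\infty([0,\infty)\times y_0(\Omega);\R^d)$. Our second main result gives global solutions for which both forms hold.

\begin{theorem}\label{thm:lip}
Assume \eqref{S} and let $(y_0,v_0)$ be admissible and smooth on $\Ob$. Then \eqref{eq:ed} has infinitely many global weak solutions with
\[
\nabla y\in L^\infty((0,\infty)\times\Omega),\qquad DW(\nabla y)\in L^\infty_{\rm loc}([0,\infty);L^1).
\]
They satisfy \eqref{eq:spatial}, and $y(t):\Ob\to y_0(\Ob)$ is a homeomorphism for every $t$.
\end{theorem}

\begin{remark}
Ball's problem asks for a properly formulated dynamic theory. Theorem \ref{thm:main} settles it for the entropy formulation in Definition \ref{def:sol}: existence holds and uniqueness fails. Theorem \ref{thm:h} shows that this formulation is far too weak to select a physical motion. We do not claim \eqref{eq:spatial} for the solutions of Theorem \ref{thm:main} (2), nor an energy inequality for those of Theorem \ref{thm:lip}. Global existence for all data with both properties remains open. Energies which stay finite at $\det F=0$ are not covered.
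\end{remark}

\subsection{Convex integration and the entropy condition}
Convex integration goes back to Nash \cite{Nas54}. M\"uller and \v Sver\'ak \cite{MS03} and Sz\'ekelyhidi \cite{Sze04} used it to find irregular critical points of specially constructed quasiconvex and polyconvex integrals. De Lellis and Sz\'ekelyhidi \cite{DLS10} showed that the local energy inequality does not give uniqueness for the Euler equations. Wiedemann \cite{Wie11} obtained global weak Euler solutions for all data without an energy inequality, and Theorem \ref{thm:lip} is a result of that kind. For recent work on gas dynamics see \cite{BM26,MQ26}. Mao and Qu \cite{MQ25a,MQ25b} constructed non-unique weak solutions of certain elastic wave systems with special nonlinearities, without the entropy condition.

\subsection{Previous results on existence}
Classical solutions of \eqref{eq:ed} exist for a short time under strong ellipticity and compatibility conditions \cite{DH85}. Elastic waves may form singularities \cite{Joh84}. In $\R^3$, small data give global classical solutions under a null condition \cite{Age00,Sid00}. In one dimension, compensated compactness yields entropy solutions for large data \cite{DiP83}. In higher dimensions the minors of $\nabla y$ are weakly continuous, which is the basis of \cite{DST01}, but no compactness is known for the stress.

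\subsection{Previous results on uniqueness}
Weak-strong uniqueness has been proved by the relative entropy method for rank-one convex energies under a small oscillation assumption \cite{Daf86}, for polyconvex energies \cite{DST12}, and for quasiconvex energies \cite{KS19}. These arguments control $DW$ by $W$, either through growth conditions or by confining $F$ to a compact set on which $W$ is smooth. Lemma \ref{lem:chain} shows that such a control fails near $\det F=0$ for every energy satisfying \eqref{W}.

\subsection{Ideas of the proof}

\subsubsection{Ideas in the $W^{1,p}$ scales}
The design of the iteration comes from the work of L\"u, R\"ockner and Zhu \cite{LRZ25} on Lagrangian trajectories of Euler flows, which in turn builds on Isett \cite{Ise22}. They treat a momentum equation and a scalar conservation law in one scheme, with a stress error $R$ and a flux error $M$. One family of building blocks removes $M$. Its unwanted contribution to the momentum equation is either removed by a second family with disjoint support, or made negligible by a choice of scales. We use both devices, with the energy balance as the scalar law.

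The building blocks have to be different, since \eqref{eq:ed} has no convective term. We show that for every rank-one matrix $A$ there are bounded, nearly singular matrices $F_\theta$ with
\[
\theta DW(F_\theta)\to A,\qquad\theta W(F_\theta)\to0\qquad(\theta\to0).
\]
Material in this state, with velocity $u$ and volume fraction $\theta$, carries the mean stress $A$ and the mean energy flux $A^Tu$ at almost no cost in energy. A moving block with $A=\be_1\otimes M$ and $u=\be_1$ removes $M$. Blocks at rest, placed on disjoint sets, remove $R-\be_1\otimes M$. A last block stores the surplus energy in a fast shear wave, scaled so that the stress error it creates is small. We arrange the blocks as a laminate, in the manner of \cite{MS03,DLS10}. The use of rare, very large atoms is familiar from staircase laminates \cite{Far03,CT22}.

\subsubsection{Ideas in the Lipschitz scale}
If $F$ is bounded, we may test \eqref{eq:mom} with functions of $y$. Then only $\tau(F)$ appears, and under \eqref{S} it is controlled by the energy. This observation is used in statics in \cite{Bal02}. Combined with a relative energy of the type used for compressible fluids \cite{FJN12}, it gives Theorem \ref{thm:main} (1).

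For Theorem \ref{thm:lip} we keep the error symmetric and positive definite in spatial coordinates. We remove it by thin longitudinal pulses of large speed $c$ and volume fraction of order $c^{-2}$. Inside a pulse the material is almost totally compressed, and outside it is barely stretched. Hence the Lipschitz constant hardly grows.

\subsection{Organization of the paper}
Section \ref{sec:2} states the first iteration and proves Theorems \ref{thm:main} and \ref{thm:h}. That iteration is carried out in Section \ref{sec:3}. Section \ref{sec:4} derives Theorem \ref{thm:lip} from a second iteration, which is carried out in Section \ref{sec:5}. Appendix \ref{app:A} contains auxiliary facts, and Appendix \ref{app:B} contains the localized plane waves.

\medskip
\noindent{\bf Notations.} Function spaces are taken over $\Omega$ unless stated otherwise. The standard basis of $\R^d$ is $\be_1,\dots,\be_d$. Matrices carry the Frobenius norm, $(a\otimes n)_{ij}=a_in_j$, and the divergence acts on rows. For $V\subset\R^{1+d}$ we put $V_t=\{x:(t,x)\in V\}$. A bounded open set $V$ is \emph{regular} if $|(\partial V)_t|=0$ for every $t$. Balls are regular. Given balls $B_1,\dots,B_l$, the associated \emph{cells} are the sets $B_j\setminus\bigcup_{i<j}\overline{B_i}$. They are regular and disjoint, and they cover each time slice of $\bigcup_jB_j$ up to a null set.

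\section{Construction of non-unique entropy solutions in $W^{1,p}$ scales}\label{sec:2}

Assume \eqref{W} and fix admissible data. A \emph{state} is a point
\[
z=(v,F,\Sigma,e,q)\in\R^d\times\R^{d\times d}\times\R^{d\times d}\times\R\times\R^d.
\]
If $F\in\M_+$, its stress error, flux error and energy gap are
\[
R=\Sigma-DW(F),\qquad M=q-DW(F)^Tv,\qquad r=e-\eta(v,F).
\]
We work in the open set $\cU=\{z:\det F>0,\ r>0\}$. Errors and increments are measured, respectively, by
\[
\fd(z)=|R|+|M|+r,\qquad\fn(z)=|v|^2+|\Sigma|+|e|+|q|.
\]

A \emph{subsolution} consists of $y\in C^1([0,\infty)\times\Ob)$ and continuous fields $\Sigma,e,q$ on $[0,\infty)\times\Ob$ with the following properties:
\begin{itemize}
\item $y=y_0$ at $t=0$ and on $\partial\Omega$, and $\det\nabla y>0$ everywhere;
\item \eqref{eq:mom} holds, and \eqref{eq:en} holds with equality;
\item $z=(\partial_ty,\nabla y,\Sigma,e,q)$ takes values in $\cU$ on $(0,\infty)\times\Omega$.
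\end{itemize}
Its defect is $\cD(t)=\int_\Omega\fd(z(t,x))\,dx$. Note that $\int_\Omega e(t)\,dx=E_0$ for all $t$.

\begin{proposition}\label{prop:A}
There is $C_0=C_0(d)$ with the following property. Let a subsolution, a compact interval $I\subset(0,\infty)$, and numbers $\eps>0$ and $p\in[1,\infty)$ be given. Then there is a subsolution, denoted by primes, such that
\begin{align}
\|y'-y\|_{C^0}+\|F'-F\|_{L^p}+\big|\{x:F'\neq F\}\big|&\leq\eps&&\text{for all }t\geq0,\label{A1}\\
\int_\Omega\fn(z'-z)\,dx&\leq C_0\big(\cD(t)-\cD'(t)\big)+\eps&&\text{for all }t\geq0,\label{A2}\\
\cD'(t)&\leq\eps&&\text{for all }t\in I.\label{A3}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:h}]
The field $\partial_t^2\bar y$ vanishes on $\partial\Omega$, so its extension by zero is continuous. With the operator $\mathcal B$ of Appendix \ref{app:div}, set $y^0=\bar y$ and
\[
\Sigma^0=\Big(\int_{-\infty}^{x_1}\partial_t^2\bar y\,dx_1\Big)\otimes\be_1,\qquad
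e^0=\eta(\partial_t\bar y,\nabla\bar y)+\frac{E_0-\bar E(t)}{|\Omega|},\qquad q^0=\mathcal B\,\partial_te^0.
\]
Here $\partial_te^0$ is continuous with zero spatial mean, and $e^0(0)=\eta_0$. So this is a subsolution.

For $k\geq1$ we obtain $(y^k,z^k)$ from $(y^{k-1},z^{k-1})$ by Proposition \ref{prop:A}, with the interval $I_k=[1/(k+1),k+1]$, the exponent $p+k$, and a tolerance $\eps_k\leq2^{-k}\eps/(1+|\Omega|)$ which also satisfies \eqref{eq:tol}.

By \eqref{A1}, $y^k$ converges to some $y$ in $C^0$ and in every $W^{1,s}$, $s<\infty$, uniformly in $t\geq0$, and $y$ is as close to $\bar y$ as claimed. By Lemma \ref{lem:inj}, each $y(t)$ is a homeomorphism onto $y_0(\Ob)$.

By \eqref{A2} and \eqref{A3},
\[
\int_\Omega\fn(z^{k+1}-z^k)\,dx\leq C_0\eps_k+\eps_{k+1}\qquad\text{on }I_k.
\]
Hence $v^k\to v$ in $L^2$ and $(\Sigma^k,e^k,q^k)\to(\Sigma,e,q)$ in $L^1$, locally uniformly in $t\in(0,\infty)$. Summing \eqref{A2} over all steps gives
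\[
\sum_{k\geq1}\int_\Omega\fn(z^k-z^{k-1})\,dx\leq C_0\cD^0(t)+\eps\qquad(t\geq0).
\]
So $(\Sigma^k,e^k,q^k)$ is bounded in $L^\infty(0,T;L^1)$ for each $T$. Also $\|v^k(t)\|_{L^2}^2\leq2\int e^k(t)\,dx=2E_0$. By dominated convergence in time, $v=\partial_ty$ and the limit satisfies \eqref{eq:mom}, and \eqref{eq:en} with equality.

Fix $t>0$. By \eqref{A1} and the Borel--Cantelli lemma, the sequence $F^k(t,x)$ is eventually constant for a.e. $x$. Thus $\det F(t)>0$ a.e. Since $\cD^k(t)\to0$, passing to an a.e. convergent subsequence gives
\[
\Sigma=DW(F),\qquad e=\eta(v,F),\qquad q=DW(F)^Tv\qquad\text{a.e. in }\Omega.
\]
So $y$ is a conservative entropy solution, with energy $E_0$ at every $t>0$.

It remains to check the continuity of $v$ at $t=0$. By \eqref{eq:mom}, $v(t)\rightharpoonup v_0$ in $L^2$ as $t\to0$. By Fatou's lemma, $\liminf_{t\to0}\int W(F(t))\,dx\geq\int W(\nabla y_0)\,dx$. Energy conservation gives $\limsup_{t\to0}\|v(t)\|_{L^2}\leq\|v_0\|_{L^2}$, so the convergence is strong.
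\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove part (1). Bars refer to the classical solution. Put $w=y-\bar y$ and $\bar a=\partial_t^2\bar y=\div DW(\bar F)$. Constants may depend on $\bar y$ and $\|F\|_{L^\infty}$.

By Lemma \ref{lem:inj}, $\bar y(t)$ is a diffeomorphism onto $y_0(\Ob)$. Hence there is $u\in C_c^\infty([0,T]\times\R^d;\R^d)$ with $u(t,\bar y)=\bar v$, and it vanishes on $y_0(\partial\Omega)$. Define
\[
U=u(t,y),\qquad A=\partial_tu+(\nabla u)u,\qquad\Pi(y,F)=\tau(F):\nabla u(t,y).
\]
Then $A(t,\bar y)=\bar a$ and $\partial_tU=A(t,y)+\nabla u(t,y)(v-U)$. Therefore
\begin{equation}\label{eq:U}
|\partial_tU-\bar a|\leq C(|w|+|v-U|),\qquad|U-\bar v-\nabla u(t,\bar y)w|\leq C|w|^2.
\end{equation}
Consider the relative energy
\begin{align*}
\mathcal H(t)&=\int\Big(\tfrac12|v-U|^2+W(F)-W(\bar F)-DW(\bar F):\nabla w\Big)dx\\
&=\int\eta(v,F)\,dx+\int\Big(-v\cdot U+\tfrac12|U|^2-W(\bar F)+\bar a\cdot w\Big)dx.
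\end{align*}
In the second line, the first integral is at most $E_0$ for a.e. $t$ by \eqref{eq:en}, and the second equals $-E_0$ at $t=0$. Using Lemma \ref{lem:test} and $\partial_tW(\bar F)=\Pi(\bar y,\bar F)$, we get for a.e. $t$
\begin{equation}\label{eq:H}
\mathcal H(t)\leq\int_0^t\!\!\int\Big((v-U)\cdot(\bar a-\partial_tU)+\Pi(y,F)-\Pi(\bar y,\bar F)+\partial_t\bar a\cdot w+\bar a\cdot(U-\bar v)\Big).
\end{equation}
Since $\Pi(y,F)=DW(F):\nabla[u(t,y)]$, the differential of $\Pi$ at $(\bar y,\bar F)$, applied to $(w,\nabla w)$, is
\[
\Pi_1=\partial_tDW(\bar F):\nabla w+DW(\bar F):\nabla\big[\nabla u(t,\bar y)w\big].
\]
As $w=0$ on $\partial\Omega$, we have $\int\Pi_1\,dx=-\int(\partial_t\bar a\cdot w+\bar a\cdot\nabla u(t,\bar y)w)\,dx$. So \eqref{eq:U} and \eqref{eq:H} give
\begin{equation}\label{eq:H2}
\mathcal H(t)\leq C\int_0^t\!\!\int\Big(|v-U|^2+|w|^2+|\Pi(y,F)-\Pi(\bar y,\bar F)-\Pi_1|\Big).
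\end{equation}

Let $h(J|\bar J)=h(J)-h(\bar J)-h'(\bar J)(J-\bar J)\geq0$, and let $J_0=\frac12\min\{1,\min\bar J\}$. Where $J\geq J_0$, the pair $(y,F)$ stays in a compact subset of $\R^d\times\M_+$, so the last term in \eqref{eq:H2} is at most $C(|w|^2+|\nabla w|^2)$. Where $J<J_0$, we have $|\nabla w|\geq1/C$. By \eqref{S}, that term is then at most
\[
C(1+J|h'(J)|)\leq C(1+h(J))\leq C\big(|\nabla w|^2+h(J|\bar J)\big).
\]
Thus $\mathcal H(t)\leq C\int_0^tX$, where
\[
X(t)=\int\big(|v-U|^2+|w|^2+|\nabla w|^2+h(J|\bar J)\big)\,dx.
\]

For a lower bound, the convexity of $G$ gives
\[
W(F)-W(\bar F)-DW(\bar F):\nabla w\geq\kappa|\nabla w|^2+h(J|\bar J)+\beta\cdot\big(m(F)-m(\bar F)-Dm(\bar F)\nabla w\big),
\]
where the smooth field $\beta(t,x)$ is built from $DG(m(\bar F))$ and $h'(\bar J)$. The last term is a combination, with smooth coefficients, of minors of $\nabla w$ of order $j\geq2$. We integrate it by parts, using
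\[
dw^{i_1}\wedge\dots\wedge dw^{i_j}=d\big(w^{i_1}dw^{i_2}\wedge\dots\wedge dw^{i_j}\big).
\]
Since $\nabla w$ is bounded, its integral is at most $C\int|w||\nabla w|\,dx$ in absolute value. Hence $X\leq C(\mathcal H+C\|w\|_{L^2}^2)$. Finally $|\partial_tw|\leq|v-U|+C|w|$, so $\|w(t)\|_{L^2}^2\leq C\int_0^tX$. We conclude that $X(t)\leq C\int_0^tX$ for a.e. $t$. As $X$ is bounded, Gronwall's inequality gives $w=0$.

We turn to part (2). For stationary data, $y(t)=y_0$ is a solution. Otherwise we construct paths to which Theorem \ref{thm:h} applies. Let $\sigma>0$ be small. The constants below do not depend on $\sigma$.

If $v_0\neq0$, take $\bar y=y_0+f(t)v_0$ with $f(t)=\sigma(1-e^{-t/\sigma})$. Then $0<f<\sigma$ and $(f')^2\leq f'=1-f/\sigma$ for $t>0$. Hence
\[
\bar E(t)-E_0\leq-\frac{f(t)}{2\sigma}\|v_0\|_{L^2}^2+Cf(t)<0.
\]

If $v_0=0$, choose $\psi\in C_c^\infty(\Omega;\R^d)$ with $\int DW(\nabla y_0):\nabla\psi\,dx=-2$. Take $\bar y=y_0+\sigma f(t)\psi$ with $f(t)=t^2/(1+t^2)$. Since $(f')^2\leq4f$,
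\[
\bar E(t)-E_0\leq2\sigma^2f(t)\|\psi\|_{L^2}^2-\sigma f(t)<0\qquad(t>0).
\]

In both cases $\det\nabla\bar y>0$, so Theorem \ref{thm:h} gives a solution. Moreover, the closure in $C([0,T]\times\Ob)$ of the set of these solutions contains $\bar y$ for every small $\sigma$. That set is therefore infinite.
\end{proof}

\section{Proof of Proposition \ref{prop:A}}\label{sec:3}

We first describe the admissible oscillations. We then build the nearly collapsed states and use them to remove the errors of a constant state. The last step localizes the construction.

\subsection{Waves and laminates}
Let $\Lambda$ be the set of states of one of the forms
\begin{align}
&(0,0,B,\alpha,b),\qquad\text{where }Bn=0\text{ and }b\cdot n=0,\tag{I}\label{I}\\
&(-ca,\ a\otimes n,\ c^2a\otimes n,\ 0,\ 0),\tag{II}\label{II}
\end{align}
with a unit vector $n$, vectors $a,b\in\R^d$, a matrix $B$ and numbers $\alpha,c\in\R$. Along these directions $\det F$ is affine, and $r$ is concave by \eqref{W}. So a segment with direction in $\Lambda$ and endpoints in $\cU$ lies in $\cU$.

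To \emph{split} an atom $z\in\cU$ means to replace $\delta_z$ by $(1-\theta)\delta_{z^-}+\theta\delta_{z^+}$, where
\[
z=(1-\theta)z^-+\theta z^+,\qquad0<\theta<1,\qquad z^\pm\in\cU,\qquad z^+-z^-\in\Lambda.
\]
A \emph{laminate} with barycenter $z$ is a measure $\sum_i\nu_i\delta_{z_i}$ obtained from $\delta_z$ by finitely many splittings. We list its atoms with repetitions. Its \emph{skeleton} is the union of $\{z\}$ and all segments $[z^-,z^+]$ used. It is a compact subset of $\cU$.

\subsection{Nearly collapsed states}

\begin{lemma}\label{lem:chain}
Let $v,u\in\R^d$, $F\in\M_+$, and let $A$ have rank one. There are an integer $l$ and, for $\theta>0$, pairs $(v_{(i)},F_{(i)})$, $0\leq i\leq l$, starting at $(v,F)$, with the following properties.
\begin{enumerate}
\item The $i$-th difference has the form $(-c_ia_i,a_i\otimes n_i)$ with $|n_i|=1$ and $c_i\in\{0,1\}$.
\item All pairs converge as $\theta\to0$. Moreover $\det F_{(i)}\to\det F$ for $i<l$, and $0<\det F_{(l)}\to0$.
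\item $v_{(l)}=u$, $\theta W(F_{(l)})\to0$ and $\theta DW(F_{(l)})\to A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $d\geq2$, we can write $-A=sQ_1(\be_1\otimes\be_1)Q_2$ with $s>0$ and $Q_1,Q_2\in SO(d)$. Put
\[
F_*=Q_1\diag(0,s,1,\dots,1)Q_2,\qquad F^\sharp=Q_1\diag(s^{-1}\det F,s,1,\dots,1)Q_2.
\]
Then $\det F_*=0$, $\cof F_*=-A$, $\det F^\sharp=\det F$, and $F^\sharp-F_*$ has rank one.

By \eqref{W}, the function
\[
H\mapsto\theta W(H)+\det H+|H-F_*|^2
\]
has a minimizer $F_\theta$ in $\M_+$. Its minimum tends to zero as $\theta\to0$, as one sees by inserting a fixed $H\in\M_+$ close to $F_*$. All three terms are nonnegative, so $F_\theta\to F_*$ and $\theta W(F_\theta)\to0$. The first order condition gives
\[
\theta DW(F_\theta)=-\cof F_\theta-2(F_\theta-F_*)\to A.
\]

The group $SL(d)$ is generated by the matrices $\Id+\alpha\,\be_i\otimes\be_j$, $i\neq j$. So there are matrices $F=H_0,H_1,\dots,H_j=F^\sharp$ of equal determinant with rank-one consecutive differences. Put $H_{j+1}=F_*$. Let $a=v-u$ and choose a unit vector $n\perp F^{-1}a$, so that $\det(F+a\otimes n)=\det F$.

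The chain begins with
\[
(v,F),\qquad(u,F+a\otimes n),\qquad(u,F).
\]
From here on the velocity is $u$. We add the $d$ columns of $F_\theta-F_*$ one at a time. We then pass through $H_i+F_\theta-F_*$ for $i=1,\dots,j+1$, ending at $F_\theta$. Only the first step has $c_i=1$, and (1)--(3) follow.
\end{proof}

\subsection{Removing the errors of a constant state}

\begin{lemma}\label{lem:lam}
There is $C_0=C_0(d)$ such that for all $z\in\cU$, $\eps>0$ and $p\in[1,\infty)$ some laminate $\sum_i\nu_i\delta_{z_i}$ with barycenter $z$ satisfies
\begin{gather*}
\sum_i\nu_i\,\fd(z_i)<\eps,\qquad\sum_i\nu_i\,\fn(z_i-z)<C_0\,\fd(z),\\
\sum_{i:F_i\neq F}\nu_i\big(1+|F_i-F|^p\big)<\eps.
\end{gather*}
\end{lemma}

\begin{proof}
Let $R,M,r$ be the errors of $z$. Fix $\delta\in(0,1)$ so small that $\rho:=r-(d+3)\delta>0$. We will let $\theta\to0$ first and $\delta\to0$ afterwards.

\emph{Step 1: separating the blocks.} Define
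\[
A_0=\be_1\otimes M,\quad u_0=\be_1,\qquad A_j=\big((R-A_0)\be_j\big)\otimes\be_j,\quad u_j=0\quad(1\leq j\leq d).
\]
Then $\sum_jA_j=R$, $\sum_jA_j^Tu_j=M$ and $\sum_j|A_j|\leq C(d)(|R|+|M|)$. Put
\[
\omega_j=(0,0,A_j,\delta,A_j^Tu_j)\quad(0\leq j\leq d),\qquad\omega_{d+1}=(0,0,0,\delta+\rho,0).
\]
Each $\omega_j$ is of type \eqref{I}; for $j\leq d$ take $n\in\ker A_j$. Let
\[
\hat z_j=z-\sum_{i\leq j}\omega_i,\qquad\hat z_{-1}=z,\qquad Z_j=\hat z_j+\theta^{-1}\omega_j.
\]
All these states have the same $(v,F)$ and lie in $\cU$. We split successively
\[
\hat z_{j-1}=(1-\theta)\hat z_j+\theta Z_j,\qquad j=0,\dots,d+1.
\]
The main atom $\hat z_{d+1}$ has no stress error and no flux error. It satisfies $\fd(\hat z_{d+1})=\delta$ and $\fn(\hat z_{d+1}-z)\leq\fd(z)$. Each $Z_j$ has weight at most $\theta$.

\emph{Step 2: the stress and flux blocks.} Let $j\leq d$. If $A_j=0$, we keep $Z_j$. Then both $\theta\fd(Z_j)$ and $\theta\fn(Z_j-z)$ tend to $\delta$.

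Otherwise, apply Lemma \ref{lem:chain} with $A=A_j$ and $u=u_j$. Let $\zeta_i$ be the state \eqref{II} with parameters $a_i,n_i,c_i$. Starting from $P_0=Z_j$, split
\[
P_{i-1}=(1-\delta)P_i+\delta P_i',\qquad P_i=P_{i-1}+\zeta_i,\qquad P_i'=P_{i-1}-(\delta^{-1}-1)\zeta_i,
\]
for $i=1,\dots,l$.

We check that these points lie in $\cU$ for small $\theta$. Their $(v,F)$-components converge as $\theta\to0$. The determinant is affine along each step. So the limiting determinant of $P_i'$ is $\det F$ for $i<l$, and $\delta^{-1}\det F$ for $i=l$. Hence at all points except $P_l$ the determinant is positive and $\eta$ and $DW$ are bounded. At $P_l$ the determinant is positive and $\eta=o(\theta^{-1})$. All the points have the same component $e\geq\delta/\theta$, so their energy gaps are positive.

At each of these points $\theta(\Sigma,e,q)\to(A_j,\delta,A_j^Tu_j)$. With $\gamma_j=|A_j|+|A_j^Tu_j|+\delta$, Lemma \ref{lem:chain} (3) therefore gives
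\[
\theta\fd(P_l)\to\delta,\qquad\theta\fd(P_i')\to\gamma_j,\qquad\theta\fn(P_l-z)\to\gamma_j,\qquad\theta\fn(P_i'-z)\to\gamma_j.
\]
The atoms $P_i'$ have total weight at most $l\delta\theta$, and $l$ does not depend on $\delta$.

\emph{Step 3: the energy block.} Choose $a$ with $|a|=\delta^{-1}$, a unit vector $n\perp F^{-1}a$, and $c>0$ with $\frac12c^2|a|^2=\rho/\theta$. Split $Z_{d+1}$ with equal weights into
\[
Z^\pm=Z_{d+1}\pm(-ca,\ a\otimes n,\ c^2a\otimes n,\ 0,\ 0).
\]
The matrices $F\pm a\otimes n$ do not depend on $\theta$ and have determinant $\det F$. The kinetic energy is $\rho/\theta+O(\theta^{-1/2})$. Hence $\theta r(Z^\pm)\to\delta$, and $Z^\pm\in\cU$ for small $\theta$. The flux error is $O(\theta^{-1/2})$, and $\theta c^2|a|=2\rho\delta$. Thus
\[
\theta\fd(Z^\pm)\to\delta+2\rho\delta,\qquad\theta\fn(Z^\pm-z)\to3\rho+2\rho\delta+\delta.
\]

\emph{Step 4: conclusion.} Adding the contributions and using $\delta,\rho\leq r$, we obtain
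\[
\limsup_{\theta\to0}\sum_i\nu_i\fd(z_i)\leq C(z)\delta,\qquad\limsup_{\theta\to0}\sum_i\nu_i\fn(z_i-z)\leq C(d)\fd(z).
\]
The atoms with $F_i\neq F$ have total weight at most $(d+2)\theta$, and their matrices $F_i$ stay bounded as $\theta\to0$. It suffices to choose $\delta$ small and then $\theta$ small.
\end{proof}

\subsection{The perturbation and the inductive estimates}
Let $\eps'>0$. Choose a compact set $\Omega'\subset\Omega$ with $\int_{\Omega\setminus\Omega'}\fd(z)\,dx\leq\eps'$ for $t\in I$.

For each point $\xi\in I\times\Omega'$, apply Lemma \ref{lem:lam} to $z(\xi)$ with tolerance $\eps'$. Write the atoms as $z(\xi)+\zeta_i$ and the skeleton as $z(\xi)+L$. By continuity, there are a compact neighborhood $L'$ of $L$ and a ball $B\Subset(0,\infty)\times\Omega$ around $\xi$ such that
\begin{equation}\label{eq:ball}
z(\overline B)+L'\subset\cU,\qquad\sum_i\nu_i\sup_B\fd(z+\zeta_i)<\eps',\qquad\sum_i\nu_i\fn(\zeta_i)<C_0\inf_B\fd(z).
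\end{equation}
Finitely many of these balls cover $I\times\Omega'$. Let $O$ be the union of the associated cells.

In each cell apply Lemma \ref{lem:real} to the laminate of the corresponding ball, with a tolerance $\eps''$ so small that the perturbation $\tilde z$ takes values in $L'$. Add all these perturbations to $(y,z)$. They are compactly supported solutions of the linear equations \eqref{eq:lin}. By the first condition in \eqref{eq:ball}, the result $(y',z')$ is a subsolution.

In each time slice, the part of $O$ outside the sets $V_i$ of Lemma \ref{lem:real} has measure at most $C\eps''$. There $z'$ stays in a compact subset of $\cU$ which does not depend on $\eps''$. So for small $\eps''$, \eqref{eq:ball} and Lemma \ref{lem:lam} give, for all $t\geq0$,
\begin{gather*}
\int_{O_t}\fd(z')\,dx\leq(|\Omega|+1)\eps',\qquad\int_\Omega\fn(z'-z)\,dx\leq C_0\int_{O_t}\fd(z)\,dx+\eps',\\
\int_{\{F'\neq F\}}\big(1+|F'-F|^p\big)\,dx\leq(|\Omega|+1)\eps',\qquad\|y'-y\|_{C^0}\leq\eps'.
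\end{gather*}
Since $z'=z$ outside $O$,
\[
\int_{O_t}\fd(z)\,dx=\cD(t)-\cD'(t)+\int_{O_t}\fd(z')\,dx.
\]
For $t\in I$ the set $O_t$ covers $\Omega'$ up to a null set, so $\cD'(t)\leq(|\Omega|+2)\eps'$. Taking $\eps'$ small proves \eqref{A1}--\eqref{A3}.\qed

\section{Construction of non-unique weak solutions in the Lipschitz scale}\label{sec:4}

Assume \eqref{S} and fix smooth admissible data. We write $W(F)=W_0(F)+h(\det F)$, where $W_0$ is smooth on all of $\R^{d\times d}$. Frame indifference implies that $\tau(F)$ is symmetric.

A \emph{positive subsolution} is a pair $(y,K)$, smooth on $[0,\infty)\times\Ob$, such that $y$ satisfies the initial and boundary conditions, $J>0$, the matrix $K$ is symmetric and positive definite everywhere, and
\begin{equation}\label{eq:sub}
\partial_t^2y=\div\Sigma,\qquad\Sigma:=DW(F)-KF^{-T}.
\end{equation}
In this section and the next, the defect is
\[
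\cD(t)=\int_\Omega\tr K\,\big(1+|F^{-1}|\big)\,dx\ \geq\ \|\Sigma-DW(F)\|_{L^1}.
\]

\begin{proposition}\label{prop:B}
Let a positive subsolution, a compact interval $I\subset(0,\infty)$ and $\eps>0$ be given. Then there is a positive subsolution $(y',K')$ with $|F'|\leq|F|+\eps$ everywhere, such that for all $t\geq0$
\begin{gather}
\|y'-y\|_{C^0}+\|F'-F\|_{L^1}+\|W(F')-W(F)\|_{L^1}\leq\eps,\label{B1}\\
\|v'-v\|_{L^2}^2+\big|\|v'\|_{L^2}^2-\|v\|_{L^2}^2\big|+\|\Sigma'-\Sigma\|_{L^1}\leq2\big(\cD(t)-\cD'(t)\big)+\eps,\label{B2}
\end{gather}
and
\begin{equation}\label{B3}
\cD'(t)\leq\Big(1-\frac1{2d}\Big)\cD(t)+\eps\qquad\text{for }t\in I.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
For small $\sigma>0$ and $C^1$-small $\psi\in C_c^\infty(\Omega;\R^d)$, the path
\[
y^0=y_0+\sigma(1-e^{-t/\sigma})v_0+\frac{t^2}{1+t^2}\psi
\]
satisfies the initial and boundary conditions, and has positive Jacobian $J^0$ and bounded gradient. By Lemma \ref{lem:inj}, $y^0(t)$ is a diffeomorphism onto $y_0(\Ob)$. So there is a smooth field $f$ on $[0,\infty)\times\R^d$, supported in a fixed ball in space, with
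\[
J^0f(t,y^0)=\partial_t^2y^0-\div DW(\nabla y^0).
\]
With the operator $\mathcal R$ of Appendix \ref{app:div}, put
\[
K^0=J^0\big(\pi(t)\Id-(\mathcal Rf)(t,y^0)\big).
\]
We choose the smooth function $\pi$ so large that $K^0$ is positive definite. By \eqref{eq:piola}, $(y^0,K^0)$ is a positive subsolution.

Apply Proposition \ref{prop:B} repeatedly, with $I_k=[1/(k+1),k+1]$ and tolerances $\eps_k\leq2^{-k}\eps$ satisfying \eqref{eq:tol}. Then $y^k\to y$ in $C^0\cap W^{1,1}$, uniformly in time. The limit satisfies $|y-y^0|\leq\eps$ and $|F|\leq|F^0|+\eps$, and each $y(t)$ is a homeomorphism onto $y_0(\Ob)$. By \eqref{B1} and Fatou's lemma, $J>0$ a.e. and $W(F)\in L^\infty(0,T;L^1)$ for every $T$.

By \eqref{B3}, $\cD^k\to0$ geometrically on each compact subset of $(0,\infty)$. By \eqref{B2}, $v^k$ converges in $L^2$ and $\Sigma^k$ converges in $L^1$ for each $t>0$. The limit of $\Sigma^k$ is $DW(F)$, because $F^k(t)\to F(t)\in\M_+$ a.e. and $\cD^k(t)\to0$. Summing \eqref{B2} shows that $\|v^k\|_{L^2}$ and $\|\Sigma^k\|_{L^1}$ are bounded on $[0,T]$ uniformly in $k$. We can thus pass to the limit in \eqref{eq:mom}. Lemma \ref{lem:test} gives \eqref{eq:spatial}.

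Since $\eps$ and $\psi$ can be varied, there are infinitely many solutions.
\end{proof}

\section{Proof of Proposition \ref{prop:B}}\label{sec:5}

We choose a direction and an amplitude, and then design a periodic train of pulses together with its stress. We insert it at a high frequency and correct the remaining error by a small symmetric tensor.

\subsection{Choice of directions and parameters}
If $N$ is a unit eigenvector for the largest eigenvalue of $K$ at some point, then $K-\frac1{2d}(\tr K)N\otimes N$ is positive definite near that point. Cover $I\times\Omega'$, with a large compact set $\Omega'\subset\Omega$, by finitely many balls compactly contained in $(0,\infty)\times\Omega$ on which this holds. Let $O$ be the union of the associated cells. We regard $N$ as a locally constant field on $O$.

By Lemma \ref{lem:inner}, there is a cut-off $\zeta\in C_c^\infty(O;[0,1])$ such that $\mu:=\frac1{2d}\zeta\tr K$ satisfies
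\begin{equation}\label{eq:mu}
\mathcal M(t):=\int_\Omega\mu\,(1+|F^{-1}|)\,dx\geq\frac1{2d}\cD(t)-\frac\eps2\qquad(t\in I).
\end{equation}
The matrix $K_0:=K-\mu N\otimes N$ is positive definite.

We use three parameters, chosen in this order: a small $\delta\in(0,1)$, a large speed $c$, and a large frequency $\lambda$. In Section \ref{sec:pulse}, the symbols $O(\cdot)$ and $o(\cdot)$ refer to $c\to\infty$ with $\delta$ fixed, and they are uniform on $\supp\mu$. On $O$ define
\[
\varphi=N\cdot y-ct,\qquad n=\nabla\varphi=F^TN\neq0,\qquad P=\Id-N\otimes N.
\]
Then $\varphi_t:=\partial_t\varphi=-c+O(1)$.

\subsection{Construction of the pulses}\label{sec:pulse}

\subsubsection{The stretch}
Convexity and $h(0+)=\infty$ give $h'(0+)=-\infty$. So for large $c$ the equation
\[
Jh'(\ell_-J)=-(1-\delta)c^2
\]
defines a smooth function $\ell_->0$, and $\ell_-=o(1)$. Put $\theta=\mu/c^2$ and
\[
\ell_+=\frac{1-\theta\ell_-}{1-\theta}=1+\frac{\mu+o(1)}{c^2}.
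\]
Let $\varrho$ be the $1$-periodic extension of a nonnegative mollifier supported in $[-c^{-3},c^{-3}]$. Define
\[
\chi(t,x,s)=\int_0^{\theta(t,x)}\varrho(s-s')\,ds',\qquad\ell=\ell_++(\ell_--\ell_+)\chi.
\]
Write $\av{\cdot}$ for the mean in $s$. The function $\ell$ is smooth with values in $[\ell_-,\ell_+]$. It satisfies $\av\ell=1$, and $\ell\equiv1$ where $\mu=0$.

In one period, $\ell=\ell_-$ on a set of measure $\theta+O(c^{-3})$, and $\ell\notin\{\ell_-,\ell_+\}$ on a set of measure $O(c^{-3})$. Therefore, if $f=O(c^2)$ on $[\ell_-,\ell_+]$ and $f(\ell_+)=O(1)$, then
\begin{equation}\label{eq:avg}
\av{f(\ell)}=f(\ell_+)+\mu c^{-2}f(\ell_-)+O(c^{-1}).
\end{equation}

Put $F_\ell=(P+\ell N\otimes N)F$. Then
\[
\det F_\ell=\ell J,\qquad F_\ell^TN=\ell n,\qquad(\cof F_\ell)n=JN,\qquad|F_\ell|\leq\ell_+|F|.
\]

\subsubsection{The normal stress}
Define the vector
\[
b(\ell)=\big(DW(F_\ell)-DW(F)\big)n+KN+\varphi_t^2(1-\ell)N.
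\]
Since $DW_0(F_\ell)$ is bounded,
\[
b(\ell)=\big(Jh'(\ell J)+\varphi_t^2(1-\ell)\big)N+O(1).
\]
Hence, on $[\ell_-,\ell_+]$,
\begin{equation}\label{eq:b}
\begin{gathered}
Pb=O(1),\qquad b\cdot N=O(c^2),\\
b(\ell_-)\cdot N=(\delta+o(1))c^2,\qquad b(\ell_+)=K_0N+o(1).
\end{gathered}
\end{equation}
We claim that for large $c$
\begin{equation}\label{eq:bpos}
b(\ell)\cdot N\geq\tfrac12K_0N\cdot N\qquad\text{for all }\ell\in[\ell_-,\ell_+].
\end{equation}
There are three ranges.
\begin{itemize}
\item On $[\ell_-,\delta/2]$, the monotonicity of $h'$ gives
\[
b\cdot N\geq-(1-\delta)c^2+(1-\delta/2)\varphi_t^2-O(1)\geq\delta c^2/4.
\]
\item On $[\delta/2,1]$, the map $\ell\mapsto DW(F_\ell)$ is Lipschitz uniformly in $c$. So
\[
b\cdot N\geq KN\cdot N+(\varphi_t^2-O(1))(1-\ell)\geq KN\cdot N.
\]
\item On $[1,\ell_+]$ we have $b\cdot N\geq KN\cdot N-\mu-o(1)=K_0N\cdot N-o(1)$.
\end{itemize}
This proves \eqref{eq:bpos}.

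\subsubsection{The full stress}
Define symmetric matrices $S(t,x)$ and $K_\ell(t,x,s)$ by
\[
S=P\Big\langle K+\tau(F_\ell)-\tau(F)-\ell\,\frac{b\otimes b}{b\cdot N}\Big\rangle P,\qquad
K_\ell=\ell\Big(\frac{b\otimes b}{b\cdot N}+S\Big).
\]
We have $\tau(F_\ell)=\ell Jh'(\ell J)\Id+O(1)$. This is $O(c^2)$ on $[\ell_-,\ell_+]$ and $o(c^2)$ at $\ell_-$. By \eqref{eq:avg}--\eqref{eq:bpos},
\[
S=K_0-\frac{K_0N\otimes K_0N}{K_0N\cdot N}+o(1).
\]
The limit is positive definite on $N^\perp$, and $SN=0$. Together with \eqref{eq:bpos}, this shows that $K_\ell$ is positive definite for large $c$. Also $K_{\ell_+}=K_0+o(1)$. Where $\mu=0$ we have exactly $F_\ell=F$ and $K_\ell=K$, and we extend both fields in this way outside $O$.

Let
\[
B=DW(F_\ell)-K_\ell F_\ell^{-T}-\Sigma,\qquad\Gamma_\ell=\tau(F_\ell)-K_\ell,\qquad\Gamma=\tau(F)-K.
\]
Then $BF^T=\Gamma_\ell(P+\ell^{-1}N\otimes N)-\Gamma$. From $K_\ell N=\ell b$ and the definition of $b$,
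\[
\ell^{-1}\Gamma_\ell N=DW(F_\ell)n-b=\Gamma N+\varphi_t^2(\ell-1)N.
\]
Since $\Gamma_\ell$ and $\Gamma$ are symmetric, it follows that
\begin{equation}\label{eq:B}
BF^T=\varphi_t^2(\ell-1)N\otimes N+(\ell-1)N\otimes P\Gamma N+P(\Gamma_\ell-\Gamma)P.
\end{equation}
The last term has zero mean by the definition of $S$ and $\av\ell=1$. We obtain the two identities that drive the construction:
\begin{equation}\label{eq:key}
\av B=0,\qquad Bn=\varphi_t^2(\ell-1)N.
\end{equation}

\subsubsection{Mean values}
The last term in \eqref{eq:B} is $O(c^2)$ throughout, $o(1)$ at $\ell_+$ and $o(c^2)$ at $\ell_-$. Convexity gives $h(s)\leq h(s_0)+s_0|h'(s)|$ for $s\leq s_0$. So $h(s)=o(|h'(s)|)$ as $s\to0$, and $W(F_\ell)=o(c^2)$ on $[\ell_-,\ell_+]$. Thus \eqref{eq:avg} yields
\begin{equation}\label{eq:m1}
\begin{gathered}
\av{|B|}=2\mu|F^{-1}N|+o(1),\qquad\av{\varphi_t^2(\ell-1)^2}=\mu+o(1),\\
\av{|F_\ell-F|+|W(F_\ell)-W(F)|}=o(1).
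\end{gathered}
\end{equation}
Next, $\tr K_\ell=\ell(b\cdot N+O(1))$ and $1+|F_\ell^{-1}|\leq C/\ell$, with $C$ independent of $\delta$ and $c$. By \eqref{eq:avg} and \eqref{eq:b},
\begin{equation}\label{eq:m2}
\Big|\big\langle\tr K_\ell\,(1+|F_\ell^{-1}|)\big\rangle-(\tr K-\mu)(1+|F^{-1}|)\Big|\leq C\delta+o(1).
\end{equation}

\subsection{The perturbation and the new stress}
Now $\delta$ and $c$ are fixed. For a function $f(t,x,s)$ write $f^\lambda(t,x)=f(t,x,\lambda\varphi(t,x))$. We call a smooth field \emph{negligible} if it is supported in $\supp\mu$, is bounded by $C/\lambda$, and has spatial gradient bounded by $C$, with $C$ independent of $\lambda$.

Let $g$ be the periodic function with $\partial_sg=\ell-1$ and $\av g=0$, and put
\[
y'=y+\lambda^{-1}g^\lambda N.
\]
Up to negligible terms,
\begin{equation}\label{eq:new}
F'=F_\ell^\lambda,\qquad v'=v+\varphi_t(\ell^\lambda-1)N.
\end{equation}
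So $J'>0$ for large $\lambda$, and $(F')^{-1}$ is bounded on $\supp\mu$ uniformly in $\lambda$. By Lemma \ref{lem:inj}, $y'(t)$ is a diffeomorphism of $\Omega$ onto $y_0(\Omega)$.

In the next computation the terms of order $\lambda$ cancel by the second identity in \eqref{eq:key}:
\begin{gather*}
\partial_t^2y'-\div(\Sigma+B^\lambda)=f_0^\lambda+\lambda^{-1}(\partial_t^2g)^\lambda N,\\
f_0:=\big(2\varphi_t\,\partial_t\partial_sg+\partial_t^2\varphi\,\partial_sg\big)N-\div_xB.
\end{gather*}
By the first identity in \eqref{eq:key}, $\av{f_0}=0$. Let $f_1$ be the periodic primitive of $f_0$ in $s$ with zero mean. Then $f_0^\lambda$ differs from $\div(\lambda^{-1}f_1^\lambda\otimes n/|n|^2)$ by a negligible field. By \eqref{eq:new}, $\Sigma+B^\lambda$ differs from $DW(F')-K_\ell^\lambda(F')^{-T}$ by a negligible field. Hence
\[
\partial_t^2y'=\div\big(DW(F')-K_\ell^\lambda(F')^{-T}\big)+\div Y+f
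\]
with negligible $Y$ and $f$.

Define $\hat Y$ and $\hat f$ on $y_0(\Omega)$ by
\[
\hat Y(t,y')\cof F'=Y,\qquad J'\hat f(t,y')=f,
\]
and extend them by zero to $\R^d$. They are smooth, bounded by $C/\lambda$, and Lipschitz in space uniformly in $\lambda$. So their $C^{1/2}$ norms are at most $C\lambda^{-1/2}$. Set
\[
K'=K_\ell^\lambda-J'\,\big(\mathcal R(\div\hat Y+\hat f)\big)(t,y').
\]
By \eqref{eq:piola}, $(y',K')$ solves \eqref{eq:sub}. The correction is symmetric and vanishes outside a compact time interval. By \eqref{eq:sch}, it is bounded by $C\lambda^{-1/2}$. On that time interval $K_\ell$ is uniformly positive definite. So $(y',K')$ is a positive subsolution for large $\lambda$, and $\Sigma'-\Sigma-B^\lambda\to0$ uniformly.

\subsection{The inductive estimates}
If $\Phi(t,x,s)$ is continuous, periodic in $s$, and vanishes for $(t,x)\notin\supp\mu$, then
\[
\int_\Omega\Phi^\lambda\,dx\to\int_\Omega\av\Phi\,dx\qquad\text{as }\lambda\to\infty,\text{ uniformly in }t.
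\]
For smooth $\Phi$ with compact support in $O$ this follows by one integration by parts, since $\nabla\varphi\neq0$. The general case follows by uniform approximation.

We apply this to the quantities in \eqref{eq:m1} and \eqref{eq:m2}, and to the mean-zero function $\varphi_t(\ell-1)N\cdot v$. Choose $\delta$ small, then $c$ large, then $\lambda$ large. Up to errors which are as small as we wish, uniformly in $t$, we get
\begin{gather*}
\cD'=\cD-\mathcal M,\qquad\|\Sigma'-\Sigma\|_{L^1}=2\int_\Omega\mu|F^{-1}N|\,dx,\\
\|v'-v\|_{L^2}^2=\|v'\|_{L^2}^2-\|v\|_{L^2}^2=\int_\Omega\mu\,dx.
\end{gather*}
This gives \eqref{B2}, and with \eqref{eq:mu} it gives \eqref{B3}. The last relation in \eqref{eq:m1} and $|y'-y|\leq C/\lambda$ give \eqref{B1}. Finally, on $\supp\mu$ we have $|F'|\leq\ell_+|F|+C/\lambda\leq|F|+\eps$, and elsewhere $F'=F$.\qed

\appendix

\section{Some technical tools}\label{app:A}

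\subsection{Injectivity}

\begin{lemma}\label{lem:inj}
(1) Let $y_0$ be as in the definition of admissible data. If $y\in C^1(\Ob;\R^d)$ has $\det\nabla y>0$ and $y=y_0$ on $\partial\Omega$, then $y$ is a homeomorphism of $\Ob$ onto $y_0(\Ob)$ and a diffeomorphism of $\Omega$ onto $y_0(\Omega)$.

(2) Let $y^k\in C([0,\infty)\times\Ob)$ be such that each $y^k(t)$ is a homeomorphism onto $y_0(\Ob)$. For $k\geq1$ put
\[
m_k=\min\big\{|y^k(t,x)-y^k(t,x')|:\ t\leq k,\ |x-x'|\geq\operatorname{diam}(\Omega)/k\big\}>0.
\]
Suppose that $|y^j-y^{j-1}|\leq\eps_j$, where
\begin{equation}\label{eq:tol}
\eps_j\leq2^{-j-2}m_k\qquad\text{whenever }1\leq k<j.
\end{equation}
Then the limit $y(t)$ is a homeomorphism onto $y_0(\Ob)$ for every $t$.
\end{lemma}

\begin{proof}
Part (1) is \cite[Theorem 5.5-2]{Cia88}. In part (2) we have $|y-y^k|\leq m_k/4$ for every $k\geq1$, so $y(t)$ is injective. By uniform convergence and compactness, it is continuous and has image $y_0(\Ob)$.
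\end{proof}

Condition \eqref{eq:tol} involves only earlier iterates, so it can be imposed during an iteration.

\subsection{Inverse divergence operators}\label{app:div}
Fix $s\in(d,\infty)$. The Bogovski\u\i\ operator $\mathcal B$ is a bounded linear map from the mean-zero functions in $L^s(\Omega)$ to $W_0^{1,s}(\Omega;\R^d)\subset C(\Ob;\R^d)$, and $\div\mathcal Bf=f$; see \cite[Section III.3]{Gal11}.

For $f\in C_c^\infty(\R^d;\R^d)$, let $u$ be its Newtonian potential, so that $\Delta u=f$. Put
\[
\mathcal Rf=\nabla u+\nabla u^T-(\div u)\Id.
\]
This matrix is smooth and symmetric, and $\div\mathcal Rf=f$. For $Y$ and $f$ supported in a fixed ball, the classical potential estimates \cite[Chapter 4]{GT01} give, on that ball,
\begin{equation}\label{eq:sch}
\|\mathcal R(\div Y+f)\|_{C^0}\leq C\big(\|Y\|_{C^{1/2}}+\|f\|_{C^0}\big).
\end{equation}
Since $\div\cof\nabla y=0$, smooth maps $y$ and matrix fields $Y$ satisfy the Piola identity
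\begin{equation}\label{eq:piola}
\div\big(Y(y)\cof\nabla y\big)=\det\nabla y\;(\div Y)(y).
\end{equation}

\subsection{Spatial test functions}

\begin{lemma}\label{lem:test}
Let $y$ be a weak solution with $F\in L^\infty((0,T)\times\Omega)$. Let $u\in C_c^\infty([0,T]\times\R^d;\R^d)$ vanish on $[0,T]\times y_0(\partial\Omega)$, and put $U=u(t,y)$. Then for a.e. $t\in(0,T)$
\[
\int v(t)\cdot U(t)\,dx-\int v_0\cdot U(0)\,dx=\int_0^t\!\!\int\big(v\cdot\partial_tU-\tau(F):(\nabla u)(\cdot,y)\big).
\]
\end{lemma}

\begin{proof}
Let $\vartheta\in C_c^\infty([0,T))$ and $\phi=\vartheta U$. Then $\partial_t\phi\in L^2$, $\nabla\phi\in L^\infty$ and $|\phi|\leq C\dist(x,\partial\Omega)$. Cut $\phi$ off near $\partial\Omega$, reflect it evenly in $t$, and mollify. This gives test functions $\phi_j$ such that $\partial_t\phi_j\to\partial_t\phi$ and $\phi_j(0)\to\phi(0)$ in $L^2$, while $\nabla\phi_j\to\nabla\phi$ a.e. with a uniform bound. Since $DW(F)\in L^1$, equation \eqref{eq:mom} holds for $\phi$. Finally $DW(F):\nabla U=\tau(F):(\nabla u)(t,y)$, and $\vartheta$ is arbitrary.
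\end{proof}

\section{Building blocks and auxiliary estimates in Section \ref{sec:3}}\label{app:B}

The realization of laminates by localized plane waves is standard \cite{MS03,DLS10}. We give the proof because we need estimates on every time slice.

\begin{lemma}\label{lem:inner}
Let $V$ be regular and $\eps>0$. Then $t\mapsto\mathbf 1_{V_t}$ is continuous in $L^1(\R^d)$, and there is a regular set $V'\Subset V$ with $\sup_t|(V\setminus V')_t|\leq\eps$.
\end{lemma}

\begin{proof}
If $t_j\to t$, then $\mathbf 1_{V_{t_j}}\to\mathbf 1_{V_t}$ outside the null set $(\partial V)_t$. This gives the continuity.

The compact sets $C^j=\{\dist(\cdot,\partial V)\leq1/j\}$ decrease to $\partial V$. The functions $t\mapsto|C^j_t|$ are upper semicontinuous, have compact support, and decrease to zero. By Dini's theorem they converge uniformly. For large $j$, let $V'$ be a finite union of balls which are compactly contained in $V$ and cover $V\setminus C^j$.
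\end{proof}

\begin{lemma}\label{lem:real}
Let $\sum_i\nu_i\delta_{z_i}$ be a laminate with barycenter $z$, let $V$ be regular, and let $\eps>0$. There are $\tilde y,\tilde\Sigma,\tilde e,\tilde q\in C_c^\infty(V)$ with
\begin{equation}\label{eq:lin}
\partial_t^2\tilde y=\div\tilde\Sigma,\qquad\partial_t\tilde e=\div\tilde q,
\end{equation}
such that $|\tilde y|\leq\eps$ and $\tilde z=(\partial_t\tilde y,\nabla\tilde y,\tilde\Sigma,\tilde e,\tilde q)$ has the following properties. The values of $z+\tilde z$ lie within $\eps$ of the skeleton. Moreover, there are disjoint regular sets $V_i\subset V$ with
\[
z+\tilde z=z_i\ \text{ on }V_i,\qquad\sup_t\big||(V_i)_t|-\nu_i|V_t|\big|\leq\eps.
\]
\end{lemma}

\begin{proof}
It suffices to treat one splitting $z=(1-\theta)z^-+\theta z^+$. Indeed, a further splitting of an atom $z_i$ can be carried out inside the regular set $V_i$, and the general case follows by induction with smaller tolerances.

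Let $\bar z=z^+-z^-$ be of type \eqref{I} or \eqref{II}, with $c=0$ in the first case. Put $\varphi=n\cdot x-ct$. Take the $1$-periodic function equal to $1-\theta$ on $(0,\theta)$ and to $-\theta$ on $(\theta,1)$, and mollify it at a small scale $\gamma$. The result $\beta$ has zero mean and values in $[-\theta,1-\theta]$. It equals $1-\theta$ on $I^+=(\gamma,\theta-\gamma)$ and $-\theta$ on $I^-=(\theta+\gamma,1-\gamma)$. Let $H$ be periodic with $H''=\beta$.

Take $V'$ from Lemma \ref{lem:inner} with tolerance $\gamma$, and $\chi\in C_c^\infty(V;[0,1])$ with $\chi=1$ on $V'$. Define
\[
\Psi=\lambda^{-2}\chi H(\lambda\varphi),\qquad\Phi=n\cdot\nabla\Psi.
\]
For type \eqref{II}, set
\[
\tilde y=\Phi a,\qquad\tilde\Sigma=\partial_t^2\Psi\,a\otimes n,\qquad\tilde e=0,\qquad\tilde q=0.
\]
For type \eqref{I}, set $\tilde y=0$ and
\begin{gather*}
\tilde\Sigma=(n\cdot\nabla\Phi)B-(B\nabla\Phi)\otimes n,\qquad\tilde e=\alpha\,n\cdot\nabla\Phi,\\
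\tilde q=\alpha\,\partial_t\Phi\,n+(n\cdot\nabla\Phi)b-(b\cdot\nabla\Phi)n.
\end{gather*}
In both cases \eqref{eq:lin} holds identically. Moreover $\tilde y=O(\lambda^{-1})$ and
\[
\tilde z=\chi\,\beta(\lambda\varphi)\,\bar z+O(\lambda^{-1}),
\]
and the error term vanishes on $V'$. So $z+\tilde z$ is within $O(\lambda^{-1})$ of $[z^-,z^+]$, and it equals $z^\pm$ on
\[
V^\pm=V'\cap\{\lambda\varphi\in I^\pm+\mathbb Z\}.
\]
These sets are regular because $n\neq0$.

For fixed $f\in L^1(\R^d)$ we have
\[
\int f(x)\,\mathbf 1_{I^\pm+\mathbb Z}(\lambda n\cdot x+s)\,dx\to|I^\pm|\int f\,dx\qquad(\lambda\to\infty),
\]
uniformly in $s$. The convergence is therefore uniform for $f$ in a compact subset of $L^1$. By Lemma \ref{lem:inner}, the family $\{\mathbf 1_{V'_t}\}_t$ is compact. Hence $|V^\pm_t|\to|I^\pm||V'_t|$ uniformly in $t$. We conclude by taking $\gamma$ small and then $\lambda$ large.
\end{proof}

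\end{document}
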